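\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SW}{\mathbb{SW}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Finite spectra and high dimensional Milnor-Witt stems over $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

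\begin{abstract}
For each positive odd number $t$, we construct a finite spectrum $D_t$ that
governs the motivic Adams spectral sequence over $\R$ near Milnor-Witt degree
$2^jt$. In any fixed range of degrees and pages, and for $j$ large, this part of
the spectral sequence is isomorphic to one that computes the low dimensional
motivic stable homotopy groups of $D_t$. The same spectra govern the classical
Adams spectral sequence. The homology of $D_t$ is given by an explicit finite
complex, which comes from a vanishing theorem for the cohomology of polynomial
functors.
\end{abstract}

\maketitle

\section{Introduction}

We work in the motivic stable homotopy category over $\R$, at the prime $2$.
Our subject is the Adams spectral sequence
\[
E_2=\Ext_\R^{s,f,w}\Rightarrow \hat\pi_{s,w},
\]
where $s$ is the stem, $f$ is the filtration, and $w$ is the weight.
Dugger and Isaksen \cite{DI} computed it in Milnor-Witt degrees $s-w\leq 3$,
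and Belmont and Isaksen \cite{BI} continued through degree $11$.
We show that low dimensional computations of this kind also control infinitely
many regions of arbitrarily large Milnor-Witt degree. For each positive odd
number $t$, we
\begin{enumerate}
\item Find a finite complex that computes the $\Sq^0$-periodic classes in
internal degrees $2^jt$.
\item Describe $\Ext_\R$ near these classes.
\item Identify all Adams differentials of bounded length in this region, by
means of a single finite spectrum.
\end{enumerate}

Some notation is needed to state the result. Let $A=\F_2[\xi_1,\xi_2,\ldots]$
be the classical dual Steenrod algebra, and let $H^{f,d}(A)$ be its cohomology in
internal degree $d$. There is a doubling homomorphism
\[
\delta\colon H^{f,d}(A)\to \Ext_\R^{2d-f,f,d},
\]
which takes $h_j$ to $h_{j+1}$. By \cite[Theorem 4.1]{DI}, it becomes an
isomorphism after $\rho$ is inverted. Its complex realization is the operation
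$\Sq^0$, so doubling can be iterated. Set
\[
Y_t^a=\colim\left(H^{a,t}(A)\xrightarrow{\Sq^0}H^{a,2t}(A)
\xrightarrow{\Sq^0}H^{a,4t}(A)\to\cdots\right).
\]
We will see that this sequence is eventually constant. Thus $y$ in $Y_t^a$
determines classes $y_j$ in $H^{a,2^jt}(A)$ for large $j$.

\begin{thm}
\label{thm:main}
Let $t$ be a positive odd number. There is a $2$-complete finite spectrum $D_t$,
with cells in dimensions between $-2t$ and $-1$ and with
$H_{-a}(D_t;\F_2)=Y_t^a$, and there is a spectral sequence
\[
E_2^{s,f,w}(t)=\bigoplus_a Y_t^a\otimes\Ext_\R^{s+a,f-a,w}
\Rightarrow\hat\pi_{s,w}(D_t)
\]
with the following property. Fix $(s,f,w)$ and $r\geq 2$. For all sufficiently
large $j$, the map
\[
\mu_j\colon E_2^{s,f,w}(t)\to\Ext_\R^{s+2^{j+1}t,\,f,\,w+2^jt},
\qquad y\otimes z\mapsto\delta(y_j)\cdot z,
\]
induces isomorphisms with the pages $E_2,\ldots,E_r$ of the motivic Adams
spectral sequence, and these commute with $d_2,\ldots,d_r$.

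The same holds classically, with the same spectrum $D_t$, for the maps
\[
\mu_j\colon\bigoplus_a Y_t^a\otimes\Ext_\cl^{s+a,f-a}\to\Ext_\cl^{s+2^jt,f},
\qquad y\otimes z\mapsto y_j\cdot z.
\]
\end{thm}

For example, $D_1$ is a shifted mod $2$ Moore spectrum. So the chart near
Milnor-Witt degree $2^j$ consists of two copies of the chart in \cite{DI}, and
its differentials compute the motivic homotopy groups of the Moore spectrum.

\subsection{A finite complex for the periodic classes}
The groups $Y_t^*$ are the cohomology of the Hopf algebra $P$ obtained from $A$
by adjoining all $2$-power roots. We single out a quotient $B$ of $P$ and a
$B$-comodule $V$. Theorem \ref{thm:vanishing} says that the higher cohomology of
$B$ with coefficients in any strict polynomial functor of $V$ vanishes in
integer degrees. Proposition \ref{prop:traces} describes the primitives.
Together these give a finite complex whose cohomology is $Y_t^*$.

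\subsection{Adams differentials}
Since $P$ is perfect, its cobar complex lifts canonically to a cosimplicial
$E_\infty$-ring over the sphere spectrum. We define $D_t$ as the part of degree
$t$ in the totalization. Raising to the power $2^j$ maps the cobar complex of
$P$ to the motivic cobar complex, asymptotically in $j$. The lift is rigid
enough that this map comes from a map of cosimplicial spectra, and so it
respects differentials of every length.

\subsection{Earlier work}
Adams \cite{Adams} proved that $d_2(h_{j+1})=h_0h_j^2$. Balderrama, Culver, and
Quigley \cite{BCQ} found the form of this differential over $\R$. Bruner's power
operation formulas \cite{BMMS} give further families of differentials. Burklund
and Xu \cite{BX} proved that $d_4(h_j^3)=h_0^3g_{j-2}$ for $j\geq 6$. They
conjectured that every nontrivial $\Sq^0$-family supports differentials given
by one formula for large $j$, refining Minami's New Doomsday Conjecture
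\cite{Minami}. Corollary \ref{cor:criterion} determines exactly which families
support differentials of bounded length. The behavior of iterated $\Sq^0$ on
$\Ext$ was studied by H\u{u}ng \cite{Hung} and Palmieri \cite{Palmieri}.

Several ideas are borrowed. Inverting Frobenius to stabilize cohomology is the
idea of generic cohomology \cite{CPSK}. Finite complexes near the stem $2^j$
appear in Mahowald's construction of $\eta_j$ \cite{Mahowald} and in the work of
Hunter and Kuhn \cite{HK}. The lifts of perfect rings are Lurie's spherical Witt
vectors \cite{Lurie}. Our use of reduced products is modeled on \cite{BSS}.

\subsection{What is not proved}
Theorem \ref{thm:main} does not compute the high dimensional groups
$\hat\pi_{s,w}$. It gives only an upper bound on their part of bounded
filtration (Corollary \ref{cor:bound}), because it says nothing about
differentials whose length grows with $j$. For the same reason it does not
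settle Minami's conjecture. Also, our proof gives no explicit bound on how large
$j$ must be.

\subsection{Organization of the paper}
Section \ref{sctn:back} recalls the cobar complex and the Adams spectral
sequence. Section \ref{sctn:poly} proves the vanishing theorem, and Section
\ref{sctn:periodic} applies it to $Y_t^*$. In Section \ref{sctn:Ext} we show
that $\mu_j$ is an isomorphism on $E_2$-pages. We construct $D_t$ in Section
\ref{sctn:spectra}, and we compare differentials in Section \ref{sctn:Adams}.

\subsection{Notation}
\begin{enumerate}
\item $A$ is the classical dual Steenrod algebra, with $\xi_i$ in degree
$2^i-1$. The conjugate of $\xi_i$ is $\zeta_i$.
\item Comodules are graded left comodules. For a comodule $M$ over a Hopf
algebra $\Gamma$, we write $H^{f,d}(\Gamma;M)$ for the cohomology of the cobar
complex in internal degree $d$. We omit $M$ when it is $\F_2$.
\item $\Ext_\cl^{s,f}$ is $H^{f,s+f}(A)$.
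\item $M^{(e)}$ is the $e$th Frobenius twist of $M$.
\item $\hat\pi_{*,*}(D)$ denotes the homotopy groups of the smash product of a
finite spectrum $D$ with the completed motivic sphere spectrum over $\R$.
\item $\tau_{<q}$ denotes Postnikov truncation of ordinary spectra.
\end{enumerate}

\section{Background}
\label{sctn:back}

The motivic dual Steenrod algebra over $\R$ is
\[
\F_2[\tau,\rho][\tau_0,\tau_1,\ldots,\xi_1,\xi_2,\ldots]/
(\tau_k^2=\tau\xi_{k+1}+\rho\tau_{k+1}+\rho\tau_0\xi_{k+1}),
\]
with $\eta_R(\tau)=\tau+\rho\tau_0$ and
\[
\Delta(\xi_k)=\sum_i\xi_{k-i}^{2^i}\otimes\xi_i,\qquad
\Delta(\tau_k)=\tau_k\otimes1+\sum_i\xi_{k-i}^{2^i}\otimes\tau_i.
\]
See \cite[Section 2]{DI}. Both $\xi_k$ and $\tau_k$ have weight $2^k-1$.

The \emph{Chow degree} of an element is its topological degree minus twice its
weight. On $\Ext_\R^{s,f,w}$ it is $c=s+f-2w$. The elements $\xi_k$, $\tau_k$,
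$\rho$, and $\tau$ have Chow degrees $0$, $1$, $1$, and $2$. So the cobar
complex vanishes in negative Chow degrees. In Chow degree zero it is the cobar
complex of $A$, graded by weight. This defines $\delta$.

Let $H$ be the mod $2$ motivic Eilenberg-Mac Lane spectrum, and let
$T=S^{2,1}$. Consider the cosimplicial mapping spectrum
\[
R_w^\bullet=\map(T^{\wedge w},H^{\wedge\bullet+1}).
\]
Its homotopy group $\pi_c$ is the unreduced cobar complex in weight $w$ and Chow
degree $c$. In particular, each $R_w^n$ is connective and
$\pi_0R_w^n=(A^{\otimes n})_w$. The Bousfield-Kan spectral sequence of
$R_w^\bullet$ is the Adams spectral sequence in weight $w$. The differential
$d_r$ raises $f$ by $r$ and raises $c$ by $r-1$.

We will use the change of rings theorem \cite[Appendix A1]{Ravenel}. If
$\Gamma\to\Gamma'$ is a surjection of connected commutative Hopf algebras and
$M$ is a $\Gamma$-comodule, then
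\[
H^*\bigl(\Gamma;(\Gamma\square_{\Gamma'}\F_2)\otimes M\bigr)\cong H^*(\Gamma';M),
\]
and the unit of $\Gamma\square_{\Gamma'}\F_2$ induces restriction. This passes
to filtered unions of such surjections.

\section{Cohomology of polynomial functors}
\label{sctn:poly}

Let $P$ be the perfection of $A$. It is a Hopf algebra graded by $\Z[1/2]$, and
$Y_t^a=H^{a,t}(P)$. Put $x_0=1$ and $x_i=\zeta_i^{1/2^i}$. Then $x_i$ has degree
$1-2^{-i}$, and
\[
\Delta(x_i)=\sum_{k=0}^i x_{i-k}^{1/2^k}\otimes x_k.
\]
For $e\geq0$, define the quotient Hopf algebra
\[
B_e=P/(x_1^{1/2^e},x_2^{1/2^e},\ldots),
\]
and write $B=B_0$. Each $B_e$ is a union of regraded copies of the duals of the
usual subalgebras $A(n)$ of the Steenrod algebra. Let $V$ be the $B$-comodule
with basis $v_1,v_2,\ldots$, where $v_i$ has degree $-2^{-i}$ and
\[
\psi(v_i)=\sum_{k=1}^i x_{i-k}^{1/2^k}\otimes v_k.
\]

A \emph{polynomial functor} will mean a finite direct sum of homogeneous strict
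polynomial functors over $\F_2$, in the sense of \cite{FS}. We extend these to
infinite dimensional spaces by colimits. Then $\Phi(V)$ is a graded
$B$-comodule for every polynomial functor $\Phi$. A subscript $\Z$ will denote
the sum of the parts of integer degree.

\begin{thm}
\label{thm:vanishing}
For every polynomial functor $\Phi$ and every $f>0$, the group
$H^f(B;\Phi(V))_\Z$ is zero.
\end{thm}

We begin with $H^0$. Recall that simple polynomial functors are indexed by
their highest weights, which are partitions $\lambda$. Such a functor is
\emph{restricted} if $\lambda_i-\lambda_{i+1}\leq1$ for all $i$. We need two
standard facts \cite[II.3.10, II.3.15, II.3.17]{Jantzen}.
\begin{enumerate}
\item (Curtis) If $L$ is restricted, then the vectors in $L(\F_2^N)$ killed by
the Lie algebra of strictly upper triangular matrices form the highest weight
line.
\item (Steinberg) Every simple functor has the form $L_0\otimes L_1^{(1)}$,
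where $L_0$ and $L_1$ are simple and $L_0$ is restricted.
\end{enumerate}

\begin{lemma}
\label{lem:restricted}
If $L$ is a restricted simple functor of positive degree, then
$H^0(B;L(V))_\Z$ is zero.
\end{lemma}

\begin{proof}
Project $B$ to $\F_2[x_1^{1/2^\infty}]/(x_1)$. The coaction on $V$ becomes the
matrix $g=1+\sum_{k\geq1}x_1^{1/2^k}e_k$, where $e_k$ is the elementary matrix
taking $v_{k+1}$ to $v_k$. Give a vector of torus weight $(\nu_1,\nu_2,\ldots)$
the height $\sum i\nu_i$.

Let $z$ be a nonzero homogeneous primitive. Let $z_0$ be its component of
greatest height, say $h$. The component of $L(g)z-z$ of height $h-1$ is
$\sum_k x_1^{1/2^k}e_kz_0$. Hence $e_kz_0=0$ for all $k$. The $e_k$ generate the
strictly upper triangular Lie algebra, so $z_0$ is a highest weight vector.
Therefore $z$ has degree $-\sum\lambda_i2^{-i}$. The last nonzero part of the
restricted partition $\lambda$ is $1$, so this degree is not an integer.
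\end{proof}

Next we construct primitives. Set $\gamma(T)=\sum_{i\geq1}T^{2^{-i}}v_i$, where
$T$ is a variable. Let $\gamma$ also denote the linear map that takes the $l$th
basis vector of $\F_2^r$ to $\gamma(T_l)$. For $z$ in $\Phi(\F_2^r)$, expand
\[
\Phi(\gamma)z=\sum_{\sigma\in\Z[1/2]^r}T^\sigma z_\sigma,
\qquad z_\sigma\in\Phi(V).
\]
A number is a sum of at most $n$ powers of $2$ in only finitely many ways. So
each coefficient here and below is a finite sum, which can be computed with a
finite truncation of $\gamma$.

\begin{defn}
$\Tr(\Phi)$ is the subspace of $\Phi(V)$ spanned by the $z_\sigma$, for all
$r\geq0$, all $z$ in $\Phi(\F_2^r)$, and all $\sigma$ in $\Z^r$.
\end{defn}

\begin{prop}
\label{prop:traces}
$H^0(B;\Phi(V))_\Z$ equals $\Tr(\Phi)$. Consequently, it is an exact functor of
$\Phi$.
\end{prop}

\begin{proof}
A surjection $\Phi\to\Phi''$ induces a surjection $\Tr(\Phi)\to\Tr(\Phi'')$,
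while $H^0$ is left exact. So the second statement follows from the first.

The formula for $\psi$ says that $\psi(\gamma(T))=\gamma(\theta)$, where
\[
\theta^{1/2^k}=\sum_{i\geq0}x_i^{1/2^k}\,T^{2^{-i-k}}.
\]
Thus $\sum T^\sigma\psi(z_\sigma)=\sum\theta^\sigma\otimes z_\sigma$, with one
series $\theta$ for each variable. In $B$ we have $\theta=T$. If $0<\phi<1$,
then every exponent of $T$ in $\theta^\phi$ lies in the interval $(0,\phi]$. So
$\theta^{m+\phi}=T^m\theta^\phi$ has no integer exponents when $m$ is an
integer. Comparing coefficients shows that $z_\sigma$ is primitive for $\sigma$
in $\Z^r$. Its degree is the integer $-\sum\sigma_l$.

We prove the reverse inclusion by induction on the degree $n$ of $\Phi$. The
case $n=0$ is clear. Since $\Tr$ preserves surjections, the inclusion passes
from a subfunctor and its quotient to the whole functor. So we may assume that
$\Phi=L_0\otimes L_1^{(1)}$ is simple. If $L_1$ is constant, then Lemma
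\ref{lem:restricted} applies.

Assume that $L_1$ is not constant. Because $x_i=0$ in $B$, there is an
isomorphism of comodules $V^{(1)}\cong\F_2u\oplus V$. Here $u=v_1^{(1)}$ has
degree $-1$, and $v_{i+1}^{(1)}$ corresponds to $v_i$. It takes
$\gamma(T)^{(1)}$ to $Tu+\gamma(T)$. Therefore $\Phi(V)\cong\widetilde\Phi(V)$,
up to integer shifts of summands, where
\[
\widetilde\Phi(W)=L_0(W)\otimes L_1(\F_2u\oplus W).
\]
This functor has degree less than $n$. By induction, it suffices to show that
$\Tr(\widetilde\Phi)\subseteq\Tr(\Phi)$.

Let $z$ in $\widetilde\Phi(\F_2^r)$ be homogeneous of degree $m$ in $u$. For
$\sigma$ in $\Z^r$, write $c(z,\sigma)$ for the coefficient of $T^\sigma$ in
$\widetilde\Phi(\gamma)z$. Regard $u$ as an extra basis vector, with variable
$T_0$, so that $z$ lies in $\Phi(\F_2^{r+1})$. Now consider the coefficient of
$T_0^mT^\sigma$ in $\Phi(\gamma)z$, which belongs to $\Tr(\Phi)$.

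The extra basis vector occurs only in the factor $L_1$, where it is sent to
$T_0u+\gamma(T_0)$. All exponents in $\gamma(T_0)$ are less than $1$. So taking
the coefficient of $T_0^m$ amounts to sending this vector to $u$. In the same
factor, the $l$th basis vector is sent to $T_lu+\gamma(T_l)$. Hence the
coefficient has the form
\[
c(z,\sigma)+\sum_{\kappa\neq0}c(z^\kappa,\sigma-\kappa),
\]
where $\kappa$ runs over vectors of non-negative integers and $z^\kappa$ is
homogeneous of degree $m+\sum\kappa_l$ in $u$. Descending induction on $m$ shows
that $c(z,\sigma)$ lies in $\Tr(\Phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We use induction on $f$, for all $\Phi$ at once. Write $M=\Phi(V)$. The main
step is to show that restriction $H^f(B;M)_\Z\to H^f(B_1;M)_\Z$ is injective.

Put $y_i=x_i^{1/2}$. Then $E=B\square_{B_1}\F_2$ is the exterior subalgebra of
$B$ on $y_1,y_2,\ldots$. By change of rings, restriction is induced by the
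inclusion $M\to E\otimes M$. The formulas $v_1\mapsto1$ and $v_{i+1}\mapsto y_i$
define a surjection of comodule algebras $\Sym(V)\to E$. On $\Sym^{2k}V$ it
raises degrees by the integer $k$.

Let $E_k$ be the image of $\Sym^{2k}V$. It is spanned by the products of at most
$2k$ distinct $y_i$. So $E_0=\F_2$, the union of the $E_k$ is $E$, and
$\Sym^{2k}V\to E_k/E_{k-1}$ induces an isomorphism
$\Lambda^{2k}V\cong E_k/E_{k-1}$. It suffices to show that each connecting map
\[
H^{f-1}(B;\Lambda^{2k}V\otimes M)_\Z\to H^f(B;E_{k-1}\otimes M)_\Z
\]
is zero. If $f>1$, then its source is zero by induction. If $f=1$, then
Proposition \ref{prop:traces} shows that every element of the source lifts to a
primitive of $\Sym^{2k}V\otimes M$, and hence to a primitive of $E_k\otimes M$.
This proves the main step.

Raising to the power $2^e$ identifies the surjection $B_e\to B_{e+1}$ with
$B\to B_1$, multiplying degrees by $2^e$. It identifies the $B_e$-comodule $V$
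with $\F_2^e\oplus V$, where $\F_2^e$ is a trivial comodule in integer degrees.
The functor $\Phi(\F_2^e\oplus-)$ is again polynomial. So the main step shows
that $H^f(B_e;M)_\Z\to H^f(B_{e+1};M)_\Z$ is injective for every $e$.

On the other hand, each element of the augmentation ideal of $B$ maps to zero
in $B_e$ for large $e$. A reduced cocycle of positive homological degree is a
finite sum of tensors with factors in this ideal, so it restricts to zero on
some $B_e$. The theorem follows.
\end{proof}

\section{The periodic classes}
\label{sctn:periodic}

Let $C=P\square_B\F_2$. It is the polynomial subalgebra $\F_2[x_1,x_2,\ldots]$ of
$P$. Put $\ol C=C/\F_2$.

\begin{thm}
\label{thm:finite}
Let $t$ be a positive integer. Then $Y_t^*$ is the cohomology of a complex
$K_t^*$ with
\[
K_t^a=H^{0,t}(B;\ol C^{\otimes a}).
\]
Each $K_t^a$ is finite dimensional, and it is zero unless $1\leq a\leq2t$.
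\end{thm}

\begin{proof}
As a $B$-comodule, the span of $x_1,x_2,\ldots$ is $V$ shifted by $1$. So
$\ol C^{\otimes a}$ is a direct sum of integer shifts of polynomial functors of
$V$. Change of rings and Theorem \ref{thm:vanishing} give
\[
H^{f,t}(P;C\otimes\ol C^{\otimes a})=H^{f,t}(B;\ol C^{\otimes a})=0
\quad\text{for }f>0.
\]
Therefore $H^{*,t}(P)$ is computed by the primitives of the resolution
\[
0\to\F_2\to C\to C\otimes\ol C\to C\otimes\ol C^{\otimes2}\to\cdots,
\]
and these are the groups $K_t^a$.

A monomial in $\ol C^{\otimes a}$ has $n\geq a$ factors
$x_{i_1},\ldots,x_{i_n}$, each of degree at least $1/2$. If its degree is $t$,
then $1\leq n\leq2t$ and $\sum2^{-i_l}=n-t$. There are finitely many such
monomials.
\end{proof}

Proposition \ref{prop:traces} gives explicit spanning sets for the groups
$K_t^a$.

\begin{example}
\label{ex:Y1}
For $t=1$, the only monomials are $x_1^2$ and $x_1\otimes x_1$. The classes
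$h_j$ and $h_j^2$ are nonzero for all $j$ \cite{Adams}. So $Y_1^*$ has a basis
consisting of these two $\Sq^0$-families.
\end{example}

\section{From the periodic classes to $\Ext_\R$}
\label{sctn:Ext}

In this section we show that $\mu_j$ is an isomorphism on $E_2$-pages. We first
prove a version with coefficients.

Let $A^{(m)}\subseteq A$ be the Hopf subalgebra of $2^m$th powers, and let
$A_m=A/(\xi_1^{2^m},\xi_2^{2^m},\ldots)$. Thus $\Spec A_m$ is a normal subgroup
of $\Spec A$, with quotient $\Spec A^{(m)}$. Let $Q\subseteq A$ be the
subcomodule spanned by $\xi_0=1,\xi_1,\xi_2,\ldots$.

\begin{defn}
An $A$-comodule is \emph{tame} if it has a finite filtration whose quotients are
shifts of subquotients of tensor powers of $Q$.
\end{defn}

Tame comodules are closed under subquotients, extensions, and tensor products.

\begin{lemma}
\label{lem:tame}
If $N$ is tame, then $H^0(A_m;N)$ is bounded above for all large $m$.
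\end{lemma}

\begin{proof}
We may assume that $N$ is a subquotient of $Q^{\otimes a}$. Up to a shift, the
dual of $Q$ is the free unstable module $F(1)$. By results of Massey and
Peterson, finitely generated unstable modules are closed under tensor products
and submodules \cite[Section 1.8]{Schwartz}. So the dual of $N$ is, up to a
shift, an unstable module generated in degrees at most some $d$.

The Milnor basis element $\Sq(r_1,r_2,\ldots)$ vanishes in degrees less than
$\sum r_i$. If $2^m>d$, then only elements with all $r_i<2^m$ act nontrivially
on the generators. These elements span the dual of $A_m$. So the dual of $N$ is
generated in degrees at most $d$ over the dual of $A_m$.
\end{proof}

\begin{lemma}
\label{lem:restriction}
Let $N$ be tame, and fix $q$ and $m'$. There is an integer $b$ such that, for
all large $m$, the restriction $H^{q,d}(A_m;N)\to H^{q,d}(A_{m'};N)$ is zero
for all $d>b$.
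\end{lemma}

\begin{proof}
The group $\Spec A$ acts on $H^q(A_{m'};N)$ by conjugation. The image of
restriction is invariant under $\Spec A_m$. By Lemma \ref{lem:tame}, it suffices
to show that $H^q(A_{m'};N)$ is tame.

Filter the cobar complex by powers of the augmentation ideal $I$ of $A_{m'}$.
This filtration is invariant under conjugation, and it is finite in each degree.
The associated graded Hopf algebra is primitively generated by $W=I/I^2$,
truncated at height $2^{m'}$, and it coacts trivially on $N$. By
\cite[I.4.27]{Jantzen}, the associated graded complex has $q$th cohomology
\[
\Sym^q(W\oplus W^{(1)}\oplus\cdots\oplus W^{(m'-1)})\otimes N.
\]
The iterated coproduct of $\xi_n$ shows that the conjugation coaction on $W$ is
$\xi_n\mapsto\sum_{i\geq1}\xi_{n-i}^{2^i}\otimes\xi_i$. So $W^{(e)}$ is a shift
of $Q/\langle\xi_0,\ldots,\xi_e\rangle$. Thus the displayed comodule is tame.
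It occupies finitely many filtrations, so $H^q(A_{m'};N)$ is also tame.
\end{proof}

\begin{prop}
\label{prop:product}
Let $N$ be tame, and fix $t>0$, $f$, and $d$. For all large $j$, the maps
\[
\Sq^0\colon H^{f,2^jt}(A)\to H^{f,2^{j+1}t}(A)
\]
and
\[
\bigoplus_aH^{a,2^jt}(A)\otimes H^{f-a,d}(A;N)\to H^{f,2^jt+d}(A;N)
\]
are isomorphisms.
\end{prop}

\begin{proof}
Let $N\to I^\bullet$ be the cobar resolution. Let $Z$ be the complex of
$A$-primitives of $I^\bullet$ in degree $d$. Let $Z_m$ be the complex of
$A_m$-primitives in degrees congruent to $d$ modulo $2^m$. Then $Z_m$ is a
complex of cofree $A^{(m)}$-comodules, $Z$ is a subcomplex with trivial
coaction, and $Z_{m}\subseteq Z_{m'}$ for $m\geq m'$.

The Hopf algebras $A$ and $A_m$ agree below degree $2^m$, and $N$ is bounded
below. So for large $m$ we have
\[
H^q(Z_m/Z)=\bigoplus_{k\geq1}H^{q,d+2^mk}(A_m;N).
\]
Fix $m'$ large enough for this formula. Lemma \ref{lem:restriction} gives $m$
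such that $Z_m/Z\to Z_{m'}/Z$ is zero on $H^q$ for $q\leq f$. The induced map of
hypercohomology spectral sequences is zero on $E_2$ in total degrees at most
$f$. After composing $f+1$ such maps, we may assume that
\[
\mathbb H^i(A^{(m)};Z_m/Z)\to\mathbb H^i(A^{(m')};Z_{m'}/Z)
\]
is zero for $i\leq f$.

Now take $j\geq m$. In degree $2^jt+d$ there are exact sequences
\[
\mathbb H^{f-1}(A^{(m)};Z_m/Z)\to S_m\to H^{f,2^jt+d}(A;N)\to
\mathbb H^f(A^{(m)};Z_m/Z),
\]
compatible as $m$ varies, where
\[
S_m=\bigoplus_aH^{a,2^jt}(A^{(m)})\otimes H^{f-a,d}(A;N)
\]
and the middle map is the product. We conclude that
\begin{enumerate}
\item $S_{m'}\to H^{f,2^jt+d}(A;N)$ is surjective, and
\item the kernel of $S_m\to H^{f,2^jt+d}(A;N)$ maps to zero in $S_{m'}$.
\end{enumerate}

The map $H^{a,2^jt}(A^{(m)})\to H^{a,2^jt}(A)$ is identified with $(\Sq^0)^m$
on $H^{a,2^{j-m}t}(A)$. First take $N=\F_2$, $d=0$, and $m'=1$. Then (1) says
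that $\Sq^0$ is surjective for large $j$. The groups are finite dimensional, so
$\Sq^0$ is bijective for large $j$.

In the general case, it follows that $S_m\to S_{m'}\to S_0$ are isomorphisms for
large $j$. Now (1) and (2) say that $S_0\to H^{f,2^jt+d}(A;N)$ is bijective.
\end{proof}

\begin{prop}
\label{prop:E2}
In each fixed degree, both the motivic and the classical maps $\mu_j$ are
isomorphisms on $E_2$-pages for all large $j$.
\end{prop}

\begin{proof}
The classical statement is Proposition \ref{prop:product} with $N=\F_2$.

Let $\mathcal C$ be the motivic cobar complex. First consider
$\mathcal C/(\rho,\tau)$, which is the cobar complex of
$A\otimes\Lambda(\tau_0,\tau_1,\ldots)$. The Cartan-Eilenberg spectral sequence
for this extension has $E_2^{p,c}=H^p(A;\Sym^cQ)$. This group lies in Chow
degree $c$, so the spectral sequence collapses. The comodule $\Sym^cQ$ is tame.
Thus Proposition \ref{prop:product} gives the analogue of the claim for
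$\mathcal C/(\rho,\tau)$.

Next use the short exact sequences
\[
0\to\mathcal C/\rho\xrightarrow{\tau}\mathcal C/\rho\to\mathcal C/(\rho,\tau)\to0,
\qquad
0\to\mathcal C\xrightarrow{\rho}\mathcal C\to\mathcal C/\rho\to0.
\]
They give long exact sequences of $H^*(A)$-modules. Both $\tau$ and $\rho$ raise
Chow degree, and all of these complexes vanish in negative Chow degrees.
Induction on Chow degree and the five lemma prove the claim first for
$\mathcal C/\rho$ and then for $\mathcal C$.
\end{proof}

\section{The finite spectra}
\label{sctn:spectra}

We recall the spherical Witt vectors from
\cite[Theorem 5.2.5 and Example 5.2.7]{Lurie}. For a perfect $\F_2$-algebra $k$,
there is a connective $2$-complete $E_\infty$-ring $\SW(k)$ with $\pi_0=W(k)$
and with mod $2$ homology $k$, concentrated in degree zero. For every connective
$2$-complete $E_\infty$-ring $U$, the space of $E_\infty$-maps $\SW(k)\to U$ is
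equivalent to the discrete set of ring maps $k\to\pi_0(U)/2$.

The unreduced cobar complex $P^{\otimes\bullet}$ is a cosimplicial perfect ring.
Set $X^\bullet=\SW(P^{\otimes\bullet})$. The grading of $P$ is a ring map
\[
P^{\otimes\bullet}\to P^{\otimes\bullet}\otimes\F_2[\Z[1/2]].
\]
It lifts to a map from $X^\bullet$ to the $2$-completion of
$X^\bullet\wedge\Z[1/2]_+$. Projection to the summand indexed by $t$ gives a
self-map $e_t$ of $X^\bullet$. On mod $2$ homology, $e_t$ is the projection to
degree $t$. Let $X_t^\bullet$ be the fiber of the map from $X^\bullet$ to the
$2$-completed telescope of $1-e_t$. Each $X_t^n$ is a $2$-completed wedge of
$0$-spheres, with homology $(P^{\otimes n})_t$.

\begin{defn}
$D_t$ is the totalization of $X_t^\bullet$.
\end{defn}

\begin{prop}
\label{prop:Dt}
The spectrum $D_t$ is the $2$-completion of a finite spectrum, and
$H_{-a}(D_t;\F_2)=Y_t^a$. The tower $\{\Tot_mX_t^\bullet\}$ is pro-isomorphic to
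the constant tower $D_t$.
\end{prop}

\begin{proof}
Write $\Tot_m$ for $\Tot_mX_t^\bullet$, and take $m>2t$. This spectrum has cells
in dimensions from $-m$ to $0$. Its mod $2$ homology in degree $-a$ is $Y_t^a$
for $a<m$.

Choose a map $W_m\to\Tot_m$ from a completed wedge of $(-m)$-spheres that is an
isomorphism on $H_{-m}(-;\F_2)$. Let $F_m$ be its cofiber. By Theorem
\ref{thm:finite}, the homology of $F_m$ is $Y_t^*$ and is finite dimensional.
So $F_m$ is the $2$-completion of a finite spectrum.

The composite $W_{m+1}\to\Tot_{m+1}\to\Tot_m$ is null for connectivity reasons.
Hence the map in the tower factors as $\Tot_{m+1}\to F_{m+1}\to\Tot_m$. The
composite $F_{m+1}\to\Tot_m\to F_m$ is an isomorphism on homology, and so it is
an equivalence. The proposition follows.
\end{proof}

\begin{defn}
In weight $w$, the spectral sequence $E_r(t)$ is the Bousfield-Kan spectral
sequence of the diagonal cosimplicial spectrum $X_t^\bullet\wedge R_w^\bullet$.
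\end{defn}

Each $R_w^n$ is a module over the Eilenberg-Mac Lane spectrum $H\F_2$, so
\[
\pi_*(X_t^n\wedge R_w^n)=(P^{\otimes n})_t\otimes\pi_*R_w^n.
\]
The Eilenberg-Zilber theorem gives the $E_2$-page stated in Theorem
\ref{thm:main}. It is finite dimensional in each tridegree, so the spectral
sequence converges completely. To find the abutment, totalize in the two
cosimplicial directions separately. Proposition \ref{prop:Dt} gives
$\Tot(X_t^\bullet\wedge R_w^n)\simeq D_t\wedge R_w^n$. Since $D_t$ is finite up
to completion, the abutment is $\hat\pi_{*,w}(D_t)$.

In the classical case, replace $R_w^\bullet$ by $H\F_2^{\wedge\bullet+1}$.

\begin{example}
\label{ex:D1}
By Example \ref{ex:Y1}, the spectrum $D_1$ has cells in dimensions $-1$ and
$-2$. Teichm\"uller representatives satisfy
$[(a+b)^2]\equiv[a^2]+[b^2]+2[ab]$ modulo $4$. Since $x_1$ is primitive, the
coboundary of $[x_1^2]$ in $W(P^{\otimes\bullet})$ is $2[x_1\otimes x_1]$ modulo
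$4$. So the Bockstein is nonzero, and $D_1\simeq\Sigma^{-2}S/2$.
\end{example}

\section{The Adams spectral sequence}
\label{sctn:Adams}

For a sequence of spectra or groups $U_j$, write
$\prod'_jU_j=\colim_J\prod_{j\geq J}U_j$. This reduced product commutes with
homotopy groups and finite limits. So the spectral sequence of a reduced product
of cosimplicial spectra is the reduced product of their spectral sequences.

We want to apply the universal property of $\SW$ to a ring assembled from the
spectra $R_w^\bullet$. They do not form a strictly graded $E_\infty$-ring,
because permutations of the factors of $T^{\wedge w}$ act nontrivially. The
following lemma removes this difficulty.

\begin{lemma}
\label{lem:strict}
For each $q$ there is an integer $e$ such that the objects
$\tau_{<q}R_w^\bullet$, for $w$ in $2^e\Z$, form a $2^e\Z$-graded cosimplicial
$E_\infty$-ring. The product on $\pi_0$ is the product of $A^{\otimes\bullet}$.
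\end{lemma}

\begin{proof}
The invertible object $T$ defines a map from the sphere spectrum $S$ to the
Picard spectrum of the $2$-local motivic stable category. The homotopy groups of
the target are $2$-local in degrees at least $2$. So this map factors through
the pullback
\[
S'=S_{(2)}\times_{H\Z_{(2)}}H\Z.
\]
Since $H^{\wedge\bullet+1}$ is a cosimplicial $E_\infty$-ring, we obtain a lax
symmetric monoidal functor
\[
x\mapsto\tau_{<q}\map(T^{\wedge x},H^{\wedge\bullet+1})
\]
from $\Omega^\infty S'$ to cosimplicial objects in connective spectra with
homotopy below degree $q$. All mapping spaces in the target are
$(q-1)$-truncated. So the functor factors through $\Omega^\infty\tau_{\leq q}S'$.

The fiber of $\tau_{\leq q}S'\to H\Z$ has finitely many nonzero homotopy groups,
and each is a finite $2$-group. Therefore the obstruction to a section is killed
by some $2^e$. We obtain a map $H\Z\to\tau_{\leq q}S'$ of degree $2^e$ on
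$\pi_0$. Restrict the functor along this map.

The resulting terms are identified with the $\tau_{<q}R_w^\bullet$ up to
automorphisms of $T^{\wedge w}$. These act on $\pi_0$ through
$\pi_{0,0}H=\F_2$, and so they act trivially.
\end{proof}

\begin{prop}
\label{prop:map}
For each $q$ there is a map of cosimplicial spectra
\[
X_t^\bullet\to{\prod_j}'\,\tau_{<q}R_{2^jt}^\bullet
\]
whose effect on $\pi_0/2$ takes $x$ in $(P^{\otimes\bullet})_t$ to the sequence
$(x^{2^j})_j$.
\end{prop}

\begin{proof}
Choose $e$ as in Lemma \ref{lem:strict}, and form the cosimplicial
$E_\infty$-ring
\[
U^\bullet=\colim_J\bigoplus_{u\in2^{e-J}\Z}\ \prod_{j\geq J}
\tau_{<q}R_{2^ju}^\bullet
=\bigoplus_{u\in\Z[1/2]}{\prod_j}'\,\tau_{<q}R_{2^ju}^\bullet.
\]
Each $U^n$ is connective. It is also $2$-complete, because it has finitely many
nonzero homotopy groups and they are killed by $2$.

If $x$ in $P^{\otimes n}$ has degree $u$, then $x^{2^j}$ lies in
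$(A^{\otimes n})_{2^ju}$ for all large $j$. So $x\mapsto(x^{2^j})_j$ defines a
map of cosimplicial rings $P^{\otimes\bullet}\to\pi_0U^\bullet$. The universal
property of $\SW$ lifts it to a map $X^\bullet\to U^\bullet$. Restrict to
$X_t^\bullet$, and project to the summand $u=t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The spectrum $D_t$ and the spectral sequence $E_r(t)$ were constructed in
Section \ref{sctn:spectra}. The bound on the cells comes from Theorem
\ref{thm:finite}.

Multiply the map of Proposition \ref{prop:map} by the connective cosimplicial
spectrum $R_w^\bullet$. This gives a map
\[
X_t^\bullet\wedge R_w^\bullet\to{\prod_j}'\,\tau_{<q}R_{2^jt+w}^\bullet,
\]
and hence a map of spectral sequences. In Chow degrees less than $q$, its effect
on $E_2$-pages is $z\mapsto(\mu_jz)_j$.

The pages and differentials in the theorem depend on only finitely many degrees
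of $E_2(t)$. Choose $q$ large compared with $r$ and with the Chow degrees
involved. Then truncation does not affect the corresponding pages and
differentials of the Adams spectral sequence, for any $j$.

We now use induction on $i\leq r$. Suppose that, in the relevant degrees and for
large $j$, the map $\mu_j$ induces an isomorphism on $E_i$-pages, and that the
map of spectral sequences is $z\mapsto(\mu_jz)_j$ on $E_i$. For $i=2$ this is
Proposition \ref{prop:E2}. For each $z$ in $E_i(t)$, the equation
$d_i\mu_jz=\mu_jd_iz$ holds in the reduced product. So it holds for all large
$j$. The groups involved are finite, so one bound on $j$ works for all $z$.
Passing to homology gives the inductive hypothesis for $i+1$.

In the classical case, use $T=S^1$ and
$R_w^\bullet=\tau_{\geq0}\Sigma^{-w}H\F_2^{\wedge\bullet+1}$ in Lemma
\ref{lem:strict} and Proposition \ref{prop:map}. Multiplication by $R_0^\bullet$
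gives a map
\[
X_t^\bullet\wedge H\F_2^{\wedge\bullet+1}\to
{\prod_j}'\,\tau_{<q}\Sigma^{-2^jt}H\F_2^{\wedge\bullet+1}.
\]
The rest of the argument is unchanged.
\end{proof}

The fate of a $\Sq^0$-family on finite pages is therefore a question about one
cell of one finite spectrum.

\begin{cor}
\label{cor:criterion}
Let $y$ be an element of $Y_t^a=H_{-a}(D_t;\F_2)$.
\begin{enumerate}
\item If $y$ is in the Hurewicz image of $\hat\pi_{-a,0}(D_t)$, then for each
$r$, the class $\delta(y_j)$ supports no differential of length at most $r$
when $j$ is large.
\item Otherwise, there are an integer $r$ and finitely many elements $y^{(i)}$
of $Y_t^*$ and $z_i$ of $\Ext_\R$ such that
\[
d_r(\delta(y_j))=\sum_i\delta(y^{(i)}_j)\cdot z_i\neq0
\]
for all large $j$.
\end{enumerate}
The same holds classically, with $y_j$ in place of $\delta(y_j)$ and with
$\pi_{-a}(D_t)$ in place of $\hat\pi_{-a,0}(D_t)$.
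\end{cor}

\begin{proof}
We have $\tau_{<1}R_0^\bullet=H\F_2$. So the edge map of $E_r(t)$ to Chow degree
zero is the Hurewicz map. By complete convergence, $y\otimes1$ is a permanent
cycle in $E_r(t)$ if and only if $y$ is in the Hurewicz image. Now apply Theorem
\ref{thm:main}.
\end{proof}

\begin{cor}
\label{cor:bound}
Fix $(s,f,w)$. For all large $j$, the motivic Adams $E_\infty$-page of the
sphere in degree $(s+2^{j+1}t,f,w+2^jt)$ embeds in $E_\infty^{s,f,w}(t)$, which
is a filtration quotient of $\hat\pi_{s,w}(D_t)$.
\end{cor}

\begin{proof}
Choose $r>f$ so large that $E_r^{s,f,w}(t)=E_\infty^{s,f,w}(t)$. No differential
of length at least $r$ can hit filtration $f$. So the $E_\infty$-page of the
sphere in this filtration is a subspace of its $E_r$-page. Apply Theorem
\ref{thm:main}.
\end{proof}

\begin{example}
Take $t=1$. For fixed $(s,f,w)$ and large $j$, we obtain
\[
\Ext_\R^{2^{j+1}-2+s,\,f,\,2^j+w}=
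h_j^2\cdot\Ext_\R^{s,f-2,w}\oplus h_{j+1}\cdot\Ext_\R^{s-1,f-1,w}.
\]
By Example \ref{ex:D1}, the differentials of bounded length here are those of a
spectral sequence converging to $\hat\pi_{s,w}(S/2)$. The first four Milnor-Witt
stems, as computed in \cite{DI}, determine these groups up to extension for
$s-w\leq3$. So they bound the low filtration part of the Milnor-Witt stems
$2^j-2$ through $2^j+1$ near the stem $2^{j+1}$.

This example also shows that the bound on $j$ in Theorem \ref{thm:main} must
depend on $r$. The class $h_j^2$ corresponds to the bottom cell of $S/2$, which
is a permanent cycle. But by \cite{HHR} and complex realization, $h_j^2$ is not
a permanent cycle for $j\geq7$.
\end{example}

\end{document}
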